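\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\per}{per}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Associativity and Rough Transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Benjamini by constructing a roughly transitive graph which is not quasi-isometric to any homogeneous metric space. It is the Cayley graph of a loop whose multiplication is twisted by a bounded cocycle. First, we express the associators of the loop as periods of this cocycle. Next, we attach a linear part to every quasi-isometry. Our main result then says that the graph has a homogeneous model exactly when the associators are trivial. We obtain continuum many quasi-isometry classes of examples, as well as a coarsely connected approximate group which is not coarsely equivalent to any group.
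\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A quasi-isometry turns the symmetries of a space into quasi-isometries, all with the same constants. Accordingly, a metric space is called \emph{roughly transitive} if, for some $K$ and $C$, any point can be sent to any other by a $(K,C)$-quasi-isometry of the space. Every space quasi-isometric to a \emph{homogeneous} metric space, i.e., one with a transitive isometry group, is roughly transitive. Benjamini \cite{Ben1,Ben2} asked whether there is an infinite roughly transitive graph which is not quasi-isometric to a homogeneous space. In this paper we construct such graphs, and we trace their lack of homogeneity to a lack of associativity.

The question is the next step after that of Woess, who asked whether every locally finite transitive graph is quasi-isometric to a Cayley graph. Eskin, Fisher and Whyte \cite{EFW} showed that some Diestel--Leader graphs are not, and they obtained the same conclusion for certain solvable Lie groups. All those spaces are homogeneous. In the other direction, many properties of transitive graphs persist for roughly transitive ones. See Elek and Tardos \cite{ET} for harmonic Dirichlet functions, Benjamini, Finucane and Tessera \cite{BFT} for scaling limits, and Cordes, Hartnick and Toni\'c \cite{CHT} for the spaces attached to approximate groups. As far as we know, Benjamini's question has remained open. We will prove:

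\begin{theorem}\label{thm:A}
There is a connected $12$-regular graph $\G$ such that:
\begin{enumerate}
\item[(i)] for some $K$, any vertex can be sent to any other by a $K$-bi-Lipschitz bijection of the vertex set;
\item[(ii)] $\G$ is not quasi-isometric, or even coarsely equivalent, to any metric space whose isometry group acts coboundedly.
\end{enumerate}
Such graphs fall into continuum many quasi-isometry classes.
\end{theorem}

The spaces in (ii) need not be proper or geodesic, and their isometry groups need not be locally compact.
\medskip

The construction has a parallel in the work of Fernandes and Michiels \cite{FM} on local Lie groupoids. They evaluate one long word in two different ways and call the discrepancy an \emph{associator}. They show that associators are periods, and that these periods decide whether a global groupoid exists. In their basic example the product is twisted by the area of geodesic triangles on a sphere. The twist is harmless for short words, but long words accumulate the area of the whole sphere.

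A similar effect appears here at large scale, with a bounded cocycle on a free group $\Gamma\subset SL_2(\Z)$ in place of the area. Given a quasimorphism $\phi:\Gamma\to\R$, we equip $L_\phi=\Gamma\times M_2(\R)$ with the product
\[ (g,x)(h,y)=(gh,\;x+g\,y\,A^{\phi(g)}),\qquad A=\begin{pmatrix}2&1\\1&1\end{pmatrix}. \]
This is a loop, and it sits as a coarsely dense subset in a proper geodesic space $X_\phi$. Words of length three fail to associate only by a bounded twist, which makes $X_\phi$ roughly transitive. Long words accumulate unbounded periods, which a group of isometries cannot do. Our main result is:

\begin{theorem}[Homogeneity criterion]\label{thm:B}
For a homogeneous quasimorphism $\phi$ the following are equivalent:
\begin{enumerate}
\item[(a)] $X_\phi$ is quasi-isometric to a homogeneous metric space;
\item[(b)] $X_\phi$ is coarsely equivalent to a metric space whose isometry group acts coboundedly;
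\item[(c)] the only associator of $L_\phi$ is the unit;
\item[(d)] $\phi$ is a homomorphism.
\end{enumerate}
\end{theorem}

The obstruction remains when distances are distorted only by an additive constant:

\begin{theorem}\label{thm:C}
There is a proper geodesic space which is roughly transitive with $K=1$ and is not coarsely equivalent to a homogeneous metric space.
\end{theorem}

Recall that an \emph{approximate subgroup} of a group is a symmetric subset $\Lambda$, containing the unit, such that $\Lambda^2\subset\Lambda F$ for a finite set $F$. Their large scale geometry was introduced by Bj\"orklund and Hartnick \cite{BH} and developed in \cite{CHT}. It turns out to be richer than that of groups:

\begin{corollary}\label{cor:D}
There is a finitely presented group with an approximate subgroup which, for the restriction of the word metric, is coarsely connected and is not coarsely equivalent to any group with a left-invariant metric.
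\end{corollary}

We take from \cite{FM} the notions of associator and period, but none of its theorems. Other ideas are borrowed as well. Our basic quasimorphism is due to Brooks \cite{Brooks}, and quasimorphisms are a known source of approximate subgroups \cite{BH,CHT,Hru}. That quasi-isometries preserve the fibers of bundles over bushy trees goes back to Farb and Mosher \cite{FarbMosher}. The role of the linear holonomy of such bundles was brought out by Whyte \cite{Whyte}. Section~\ref{sec:qi} follows their strategy, with full proofs, since our spaces do not come with a cocompact isometric action.
\medskip

The paper proceeds as follows. Section~\ref{sec:loops} introduces the loops and computes their associators. Section~\ref{sec:spaces} builds the spaces and graphs and shows that they are roughly transitive. Section~\ref{sec:qi} constructs the linear part of a quasi-isometry. Section~\ref{sec:main} relates associativity to homogeneity and proves the results above.
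\medskip

{\bf Notations and Conventions.}
A $(K,C)$-quasi-isometry $f$ has $C$-dense image and satisfies $K^{-1}d(u,v)-C\le d(fu,fv)\le Kd(u,v)+C$. A coarse equivalence is a map which has an inverse up to bounded distance, such that for both maps $d(fu,fv)$ is bounded in terms of $d(u,v)$. Between geodesic spaces it is a quasi-isometry, with constants depending only on these bounds. We write $|\cdot|$ for the Euclidean norm of $\R^2$ and $\|\cdot\|$ for the operator norm. A $2\times2$ matrix $B$ with determinant $\pm1$ has $\|B^{-1}\|=\|B\|$.

\section{Almost associative loops}\label{sec:loops}

In this section we define the loops $L_\phi$ and decide when they have nontrivial associators.

\subsection{The base group}

Let $\Gamma\subset SL_2(\Z)$, with unit $e$, be generated by
\[ a=\begin{pmatrix}1&3\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\3&1\end{pmatrix}. \]
On $\R P^1=\R\cup\{\infty\}$, the nonzero powers of $a$ send $\{|t|<3/2\}$ into $\{|t|>3/2\}$, and those of $b$ send $\{|t|>2/3\}$ into $\{|t|<2/3\}$. Hence every nontrivial reduced word moves the interval $(2/3,3/2)$ off itself. So $\Gamma$ is free on $a,b$, and it is a non-elementary Fuchsian group whose limit set $\Omega$ is not the whole circle. Such a limit set is a Cantor set \cite[Chapter 3]{Katok}. Every $\Gamma$-orbit in $\R P^1$ is infinite, because $a$ and $b$ are unipotent with different fixed points.

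By the singular value decomposition, $\Omega$ can be described as follows:
\begin{equation}\label{eq:limit}
\Omega=\bigl\{\ker P \;:\; P=\lim_k g_k^{-1}/\|g_k\| \text{ has rank one},\ g_k\in\Gamma\bigr\}.
\end{equation}

\begin{lemma}\label{lem:discrete}
The group $\widehat\Gamma=\{B\in GL_2(\R):\det B=\pm1,\ B\Omega=\Omega\}$ is discrete and contains $\Gamma$.
\end{lemma}

\begin{proof}
It is a closed subgroup of $GL_2(\R)$ containing $\Gamma$. Its identity component fixes the totally disconnected set $\Omega$ pointwise. A matrix which fixes three lines is scalar, so this component is trivial.
\end{proof}

\subsection{Quasimorphisms}

A \emph{quasimorphism} is a function $\phi:\Gamma\to\R$ with $\phi(e)=0$ for which the cocycle
\[ c(g,h):=\phi(g)+\phi(h)-\phi(gh) \]
is bounded. We put $D:=\sup|c|$. One calls $\phi$ \emph{homogeneous} if $\phi(g^k)=k\phi(g)$ for all $g\in\Gamma$ and $k\in\Z$. Homogeneous quasimorphisms are invariant under conjugation \cite[Section 2.2]{Calegari}.

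\begin{example}\label{ex:brooks}
Write $g$ as a cyclically reduced cyclic word. Let $\phi_0(g)$ be the number of occurrences of $ab$ minus the number of occurrences of $b^{-1}a^{-1}$. This is the homogenization of a counting quasimorphism of Brooks (\cite{Brooks}, \cite[Section 2.3]{Calegari}). Adding the exponent sum of $a$, we get a homogeneous quasimorphism $\phi_*:\Gamma\to\Z$ with
\[ \phi_*(a)=1,\qquad \phi_*(b)=0,\qquad \phi_*(ab)=2. \]
It is not a homomorphism.
\end{example}

\subsection{Definition of the loop}

Let $V=M_2(\R)$. The matrix $A$ is symmetric, with unit eigenvectors $v_\pm$ and eigenvalues $\mu^{\pm1}$, where $\mu=(3+\sqrt5)/2$. Writing $x_\pm:=xv_\pm\in\R^2$, we identify $V$ with $V_+\oplus V_-$, where $V_\pm=\R^2$. For a quasimorphism $\phi$ define $\rho(g)\in GL(V)$ by
\[ \rho(g)x:=g\,x\,A^{\phi(g)},\qquad\text{so that}\qquad (\rho(g)x)_\pm=\mu^{\pm\phi(g)}g\,x_\pm. \]
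Then
\begin{equation}\label{eq:cocycle}
\rho(g)\rho(h)x=\rho(gh)\bigl(xA^{c(g,h)}\bigr).
\end{equation}

\begin{definition}
We denote by $L_\phi$ the set $\Gamma\times V$ with the product
\[ (g,x)(h,y)=(gh,\,x+\rho(g)y). \]
\end{definition}

This product has the unit $(e,0)$, and all left and right translations are bijective. So $L_\phi$ is a loop. We regard $\Gamma=\Gamma\times\{0\}$ and $V=\{e\}\times V$ as subsets of it.

\subsection{Associators and periods}

The first part of the next definition is that of \cite{FM}, with loops in place of local groupoids.

\begin{definition}
A \emph{contraction} of a word in $L_\phi$ replaces two adjacent letters by their product. An element $u$ is an \emph{associator} if some word can be contracted both to the unit and to $u$.

A word $w=(g_1,\dots,g_n)$ in $\Gamma$ is \emph{closed} if $g_1\cdots g_n=e$. Its \emph{period} is $\per(w):=\sum_i\phi(g_i)$.
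\end{definition}

Contracting $(g,h)$ to $(gh)$ lowers $\sum_i\phi(g_i)$ by $c(g,h)$. Thus $\per(w)$ is the sum of $c$ over the triangles of a triangulated disk bounded by $w$. Each triangle contributes at most $D$, but the periods form a subgroup of $\R$, so they are either all zero or unbounded.

\begin{lemma}\label{lem:assoc}
If $w$ is a closed word and $y\in V$, then $yA^{\per(w)}-y$ is an associator.
\end{lemma}

\begin{proof}
Consider the word $(-y,g_1,\dots,g_n,y)$. Multiplying the $g_i$ first, we reach the unit. Multiplying from right to left, we reach $-y+\rho(g_1)\cdots\rho(g_n)y$, which equals $yA^{\per(w)}-y$.
\end{proof}

\begin{proposition}\label{prop:assoc}
For a homogeneous quasimorphism $\phi$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\phi$ is a homomorphism;
\item[(b)] $L_\phi$ is a group;
\item[(c)] the only associator of $L_\phi$ is the unit;
\item[(d)] all closed words in some finite index subgroup $\Gamma_0\subset\Gamma$ have period zero.
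\end{enumerate}
\end{proposition}

\begin{proof}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear, and (c)$\Rightarrow$(d) follows from Lemma~\ref{lem:assoc}. Assume (d). We may take $\Gamma_0$ normal, of index $m$. The words $(g,h,(gh)^{-1})$ show that $\phi$ is a homomorphism on $\Gamma_0$. Let $\chi:\Gamma\to\R$ be $1/m$ times the composition of the transfer $\Gamma\to\Gamma_0^{\mathrm{ab}}$ with $\phi$. The transfer of $g\in\Gamma_0$ is a product of $m$ conjugates of $g$, so $\chi=\phi$ on $\Gamma_0$. For any $g\in\Gamma$ we have $g^m\in\Gamma_0$, hence $m\chi(g)=m\phi(g)$. So $\phi=\chi$ is a homomorphism.
\end{proof}

\section{Roughly transitive spaces}\label{sec:spaces}

We now turn $L_\phi$ into a geometric object. Unless stated otherwise, $\phi$ is any quasimorphism.

\subsection{The model space}

Let $T$ be the Cayley tree of $\Gamma$ for the generators $a,b$, with edges of length one. To the vertex $g$ we attach the norm on $V$ given by
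\[ |x|_g:=\mu^{-\phi(g)}|g^{-1}x_+|+\mu^{\phi(g)}|g^{-1}x_-|=|\rho(g)^{-1}x|_e. \]
Interpolating linearly along edges, we get a norm $|\cdot|_p$ for every $p\in T$. The difference $\phi(gs)-\phi(g)$ is bounded for $g\in\Gamma$ and $s\in\{a^{\pm1},b^{\pm1}\}$. Hence there is $\kappa\geq1$ such that the norms at two points of one edge differ by a factor at most $\kappa$, and
\begin{equation}\label{eq:norms}
|x|_q\le\kappa^{d_T(p,q)+2}|x|_p\qquad(p,q\in T).
\end{equation}

\begin{definition}
Let $X_\phi:=T\times V$, with projection $\pi$ to $T$. A \emph{horizontal} segment from $(p,x)$ to $(q,x)$ has length $d_T(p,q)$. A \emph{vertical} segment from $(p,x)$ to $(p,y)$ has length $|y-x|_p$. The distance $d$ on $X_\phi$ is the infimum of the lengths of finite concatenations of such segments.
\end{definition}

\begin{lemma}\label{lem:box}
Put $\beta(r)=r+r\kappa^{r+2}$. If $u=(p,x)$ and $v=(q,y)$, then
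\[ d_T(p,q)\le d(u,v)\le d_T(p,q)+|y-x|_p\le\beta(d(u,v)). \]
\end{lemma}

\begin{proof}
The first two inequalities are clear. A path of length $r$ starting at $u$ projects into the $r$-ball around $p$. By \eqref{eq:norms}, its vertical displacements have total $|\cdot|_p$-length at most $r\kappa^{r+2}$. Now let $r$ decrease to $d(u,v)$.
\end{proof}

So $X_\phi$ is a proper length space, hence geodesic, and it has the product topology. The subset $L_\phi$ is $\frac12$-dense. Changing $\phi$ by a bounded function changes $d$ by a bounded factor.

Left translation by $u=(g,x)\in L_\phi$ extends to the homeomorphism
\[ \lambda_u:X_\phi\to X_\phi,\qquad (p,y)\mapsto(gp,\,x+\rho(g)y). \]
It preserves the lengths of horizontal segments. By \eqref{eq:cocycle},
\begin{equation}\label{eq:translation}
\mu^{-D}|y|_p\le|\rho(g)y|_{gp}\le\mu^{D}|y|_p
\end{equation}
at vertices $p$, and therefore at all points. So $\lambda_u$ is $\mu^D$-bi-Lipschitz, and $\lambda_{u'}\lambda_u^{-1}$ is a $\mu^{2D}$-bi-Lipschitz map sending $u$ to $u'$.

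\subsection{The Cayley graph}

If $\phi$ takes integer values, then $\rho(g)$ preserves the lattice $M_2(\Z)$, and $\Gamma\times M_2(\Z)$ is a subloop of $L_\phi$. Let $E_{ij}$ be the matrix units.

\begin{definition}
For integer valued $\phi$, the graph $\G_\phi$ has vertex set $\Gamma\times M_2(\Z)$. The neighbors of $(g,x)$ are the four points $(gs,x)$, with $s\in\{a^{\pm1},b^{\pm1}\}$, and the eight points $(g,x\pm\rho(g)E_{ij})$.
\end{definition}

\begin{proposition}\label{prop:graph}
The graph $\G_\phi$ is connected and quasi-isometric to $X_\phi$. It has property (i) of Theorem~\ref{thm:A}.
\end{proposition}

\begin{proof}
Adjacent vertices are at bounded distance in $X_\phi$. Conversely, the graph distance from $(g,x)$ to $(h,y)$ is at most $d_T(g,h)$ plus the sum of the absolute values of the entries of $\rho(g)^{-1}(y-x)$. So the graph is connected and, by Lemma~\ref{lem:box}, the graph distance is bounded in terms of $d$. The lattice $M_2(\Z)=\rho(g)M_2(\Z)$ is $r$-dense for $|\cdot|_g$, with $r$ independent of $g$. Hence the inclusion of the vertex set is a coarse equivalence, and therefore a quasi-isometry.

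For vertices $u,u'$, the map $\lambda_{u'}\lambda_u^{-1}$ permutes the vertices and is $\mu^{2D}$-bi-Lipschitz for $d$. So it and its inverse send adjacent vertices to vertices at uniformly bounded graph distance.
\end{proof}

\subsection{Additive distortion}

The next result is needed only for Theorem~\ref{thm:C}.

\begin{proposition}\label{prop:additive}
If $\phi$ is homogeneous and $\phi(a)\neq0$, then $X_\phi$ is roughly transitive with $K=1$.
\end{proposition}

\begin{proof}
For $y\in V_\pm$, $g\in\Gamma$ and $k\in\Z$ we have
\[ |y|_{ga^k}\le\mu^{D\mp k\phi(a)}(1+3|k|)\,|y|_g. \]
Taking $|k|$ large, with the appropriate sign, we find $R$ with this property: for each $p\in T$ and each sign, some $q$ with $d_T(p,q)\le R$ satisfies $|y|_q\le\mu^{-2D}|y|_p$ for all $y\in V_\pm$.

We claim that a path can be replaced by one with the same endpoints, no greater length, and at most four vertical segments, each parallel to $V_+$ or $V_-$. Splitting a vertical segment into its two components does not change the length. Let $y_1,\dots,y_m$ be the nonzero displacements in $V_+$, made over the points $p_1,\dots,p_m$. If $m\geq3$, there is a nontrivial relation $\sum t_iy_i=0$, and we may assume $\sum t_i|y_i|_{p_i}\geq0$. Then $t=\max t_i$ is positive. Replacing $y_i$ by $(1-t_i/t)y_i$ keeps the endpoint, does not increase the length, and removes a segment. The same applies to $V_-$, and the claim follows.

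Let $\lambda=\lambda_{u'}\lambda_u^{-1}$, and apply it to such a path. By \eqref{eq:translation}, each vertical segment is stretched by a factor at most $\mu^{2D}$. A horizontal detour of length at most $2R$ lets us make the same displacement where it is shorter by this factor. Hence $d(\lambda v,\lambda v')\le d(v,v')+8R$ for all $v,v'$, and the same holds for $\lambda^{-1}$. Since $L_\phi$ is $\frac12$-dense, these maps send any point to within $1+8R$ of any other. It remains to modify them at one point.
\end{proof}

\section{Quasi-isometries of the model spaces}\label{sec:qi}

In this section $\phi$ and $\psi$ are nonzero homogeneous quasimorphisms and $f:X_\phi\to X_\psi$ is a $(K,C)$-quasi-isometry. A quantity is \emph{controlled} if it is bounded in terms of $K,C,\phi,\psi$ alone. We fix a quasi-inverse $\bar f$ with controlled constants. The norms defined by $\psi$ are written $|\cdot|'_p$, and $\sigma_f(g)$ denotes a vertex of $T$ closest to $\pi f(g,0)$. Our aim is:

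\begin{theorem}[Linear part]\label{thm:linear}
One can attach to each such $f$ a linear automorphism $\Theta_f$ of $V$ with the following properties.
\begin{enumerate}
\item[(i)] If $f''$ is at bounded distance from $f'\circ f$, then $\Theta_{f''}=\Theta_{f'}\Theta_f$.
\item[(ii)] $\Theta_f$ either preserves $V_+$ and $V_-$ or exchanges them. We call $f$ \emph{even} or \emph{odd} accordingly.
\item[(iii)] If $f$ is even, then $\Theta_f|_{V_+}=\mu^{\tau_f}B_f$ with $\tau_f\in\R$ and $B_f\in\widehat\Gamma$. There is a controlled $R$ such that, for all $g\in\Gamma$,
\[ \|\sigma_f(g)^{-1}B_f\,g\|\le R,\qquad |\tau_f+\phi(g)-\psi(\sigma_f(g))|\le R. \]
\end{enumerate}
\end{theorem}

\subsection{Fibers are preserved}

We begin with the topological part of the argument.

\begin{lemma}\label{lem:slabs}
For each bi-infinite geodesic $\ell\subset T$ there is a subgraph $S\subset T$ such that $f(\ell\times V)$ and $S\times V$ are at controlled Hausdorff distance.
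\end{lemma}

\begin{proof}
We first reduce to continuous maps. The set $T\times V$ also carries a product CAT(0) metric, for which the boxes
\[ \{(q,y): d_T(p,q)\le r,\ |y-x|'_p\le r\} \]
are closed and convex. By Lemma~\ref{lem:box}, the $d$-ball of radius $r$ around $(p,x)$ lies in the box of size $\beta(r)$, and the box of size $r$ lies in the $d$-ball of radius $2r$. Choose a locally finite partition of unity $\{\chi_i\}$ on $X_\phi$ whose supports have diameter at most one, and points $u_i\in\supp\chi_i$. The CAT(0) barycenter of the points $f(u_i)$ with weights $\chi_i(u)$ depends continuously on $u$, and is at controlled distance from $f(u)$. So we may assume that $f$, and likewise $\bar f$, is continuous. Both maps are then proper. The CAT(0) geodesic homotopy from $\bar ff$ to the identity has tracks of bounded $d$-diameter, so it is proper too.

Give $T\times V$ the product cell structure, with $V$ divided into unit cubes. We use locally finite homology with $\Z/2$ coefficients. There are no cells of dimension above five, so a class $z\in H_5^{\mathrm{lf}}$ is a single cellular cycle and has a well-defined support. If $I$ is an edge of $T$ and $Q$ is a $3$-cube of $V$, then $I\times Q$ is a face of exactly two $5$-cells, both in $I\times V$. So the coefficient of $z$ is constant on $I\times V$, and $\supp z=S\times V$ for a subgraph $S$.

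The coefficient of a $5$-cell is the image of the class in the local homology at any interior point of the cell. For $f_*z$ this image vanishes at points outside the closed set $f(\supp z)$. Hence
\[ \supp f_*z\subset f(\supp z). \]
Since $\bar f_*f_*z=z$, we also get $\supp z\subset\bar f(\supp f_*z)$. Therefore $f(\supp z)$ lies in a controlled neighborhood of $\supp f_*z$. Now take for $z$ the fundamental cycle of $\ell\times V$.
\end{proof}

\begin{proposition}\label{prop:fibers}
For all $g\in\Gamma$ and $x\in V$, the distance from $\pi f(g,x)$ to $\sigma_f(g)$ is controlled.
\end{proposition}

\begin{proof}
Take three rays leaving $\sigma_f(g)$ along different edges, and let $\ell_1,\ell_2,\ell_3$ be their pairwise unions. Lemma~\ref{lem:slabs}, applied to $\bar f$, gives subgraphs $S_i$ such that $S_i\times V$ is at controlled Hausdorff distance from $\bar f(\ell_i\times V)$.

The point $f(g,0)$ is within $\frac12$ of each $\ell_i\times V$. So $(g,0)$ is at controlled distance from each $S_i\times V$. This distance equals $d_T(g,S_i)$, so the same is true of $(g,x)$. Applying $f$, we see that $\pi f(g,x)$ is at controlled distance from each $\ell_i$. Finally, for any point of $T$, the vertex $\sigma_f(g)$ is the closest point on at least one of the three lines.
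\end{proof}

\subsection{The map at infinity}

Let $f_g(x)\in V$ be the second coordinate of $f(g,x)$. Fix a nonprincipal ultrafilter $\omega$ on the positive integers.

\begin{lemma}\label{lem:cone}
The formula $\Theta_f(x)=\lim_\omega f_e(nx)/n$ defines a bijection of $V$ which fixes $0$ and satisfies Theorem~\ref{thm:linear}(i). There is a controlled $K_1$ such that, for all $g\in\Gamma$ and $x,y\in V$,
\begin{equation}\label{eq:bilip}
K_1^{-1}|x-y|_g\le|\Theta_f(x)-\Theta_f(y)|'_{\sigma_f(g)}\le K_1|x-y|_g.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $|x-y|_g\le1$. By Proposition~\ref{prop:fibers}, the points $(\sigma_f(g),f_g(x))$ and $(\sigma_f(g),f_g(y))$ are at controlled distance. By Lemma~\ref{lem:box}, $|f_g(x)-f_g(y)|'_{\sigma_f(g)}$ is at most a controlled constant $K_0$. Subdividing a segment, we obtain for all $x,y$
\begin{equation}\label{eq:coarse}
|f_g(x)-f_g(y)|'_{\sigma_f(g)}\le K_0\,(|x-y|_g+1).
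\end{equation}
In particular $\Theta_f$ is well defined and fixes $0$.

Let $p$ range over a bounded subset of $T$ and $x$ over $V$. Then $f(p,x)$ stays at bounded distance from $f(e,x)$, whose projection to $T$ is bounded. By Lemma~\ref{lem:box} and \eqref{eq:norms}, the second coordinate of $f(p,x)$ differs from $f_e(x)$ by a bounded amount. This has two consequences.

First, $\Theta_f(x)=\lim_\omega f_g(nx)/n$ for every $g$. So \eqref{eq:coarse} gives the upper bound in \eqref{eq:bilip}.

Second, if $f''$ is at bounded distance from $f'\circ f$, then $f''_e-f'_e\circ f_e$ is bounded. Since $f'_e$ satisfies \eqref{eq:coarse} and $f_e(nx)/n$ tends to $\Theta_f(x)$ along $\omega$, we get $\Theta_{f''}=\Theta_{f'}\Theta_f$. In particular $\Theta_{\bar f}$ is the inverse of $\Theta_f$.

By Proposition~\ref{prop:fibers} for $\bar f$, the vertex $\sigma_{\bar f}(\sigma_f(g))$ is at controlled distance from $g$. The upper bound for $\bar f$, together with \eqref{eq:norms}, now gives the lower bound in \eqref{eq:bilip}.
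\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

Write $\Theta=\Theta_f$ and $\sigma=\sigma_f$. By \eqref{eq:bilip} with $g=e$, the map $\Theta$ is bi-Lipschitz for the norm $|\cdot|_e$. The proof has three steps.
\medskip

\emph{Step 1: $\Theta$ preserves many families of parallel hyperplanes.} Let
\[ n_g:=\max_{|x|_e\le1}|x|_g=\mu^{|\phi(g)|}\|g\|, \]
and define $n'_g$ in the same way from $\psi$. Since $\Theta$ is a bi-Lipschitz bijection, \eqref{eq:bilip} shows that $n'_{\sigma(g)}/n_g$ is bounded above and away from zero.

Take any sequence $g_k\in\Gamma$. Along a subsequence, $|\cdot|_{g_k}/n_{g_k}$ converges to a seminorm
\[ N(x)=\alpha_+|Px_+|+\alpha_-|Px_-|, \]
where $P=\lim g_k^{-1}/\|g_k\|\neq0$ and $\alpha_\pm=\lim\mu^{\mp\phi(g_k)-|\phi(g_k)|}$, so that $\max\alpha_\pm=1$. We may also assume that $|\cdot|'_{\sigma(g_k)}/n'_{\sigma(g_k)}$ converges to a seminorm $N'$ of the same form. Passing to the limit in \eqref{eq:bilip}, we get
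\[ x-y\in\ker N\iff\Theta(x)-\Theta(y)\in\ker N'. \]
So $\Theta$ maps cosets of $\ker N$ homeomorphically onto cosets of $\ker N'$, and the two kernels have the same dimension. If a kernel of this form is a hyperplane, it is either $l\oplus V_-$ (\emph{type $+$}) or $V_+\oplus l$ (\emph{type $-$}), for a line $l\subset\R^2$.

Infinitely many hyperplanes of each type occur as $\ker N$. Indeed, choose $w$ with $\phi(w)<0$. Then $\|w^k\|\to\infty$, so along a subsequence $w^{-k}/\|w^k\|$ tends to a matrix of rank one, with kernel $l$ say. For $\gamma\in\Gamma$, the sequence $g_k=\gamma w^k$ has $\phi(g_k)\to-\infty$ and gives $\ker N=\gamma l\oplus V_-$. The orbit $\Gamma l$ is infinite. Using $w^{-1}$ we get type $-$.
\medskip

\emph{Step 2: $\Theta$ is linear.} Among the hyperplanes of type $+$ just found, choose three whose images have a common type. Any two of them intersect in $V_-$. So $\Theta$ maps the cosets of $V_-$ onto the cosets of one of the two summands. The same holds for $V_+$ and, since $\Theta$ is injective, the two summands obtained are different. Thus $\Theta(x_+,x_-)$ is either $(\Theta_+x_+,\Theta_-x_-)$ or $(\Theta_-x_-,\Theta_+x_+)$. Here $\Theta_\pm$ are homeomorphisms of $\R^2$ fixing $0$, and each sends three families of parallel lines to three families of parallel lines.

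Such a homeomorphism is linear. To see this, choose linear coordinates in the source and in the target for which the families are horizontal, vertical and diagonal. The map takes the form $(s,t)\mapsto(\xi(s),\eta(t))$, with $\xi(0)=\eta(0)=0$ and
\[ \xi(s+r)-\xi(s)=\eta(t+r)-\eta(t)\qquad(r,s,t\in\R). \]
So $\xi=\eta$ is additive and continuous, hence linear. This proves (ii).
\medskip

\emph{Step 3: the estimates.} Assume that $f$ is even, and write $\Theta_+=\mu^\tau B$ with $\det B=\pm1$. Restricted to $V_+$, the inequalities \eqref{eq:bilip} say that the matrix
\[ \mu^{\tau+\phi(g)-\psi(\sigma(g))}\,N_g,\qquad\text{where } N_g:=\sigma(g)^{-1}B\,g, \]
and its inverse have norm at most $K_1$. As $\det N_g=\pm1$, it follows that $\|N_g\|\le K_1$ and $|\tau+\phi(g)-\psi(\sigma(g))|\le\log_\mu K_1$.

Finally, $\sigma(g)^{-1}=N_g\,g^{-1}B^{-1}$, and the $N_g$ lie in a compact subset of $GL_2(\R)$. By \eqref{eq:limit} this gives $B\Omega\subset\Omega$. The same argument for $\bar f$ gives $B^{-1}\Omega\subset\Omega$. So $B\in\widehat\Gamma$, and (iii) holds. \qed

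\section{Associativity and homogeneity}\label{sec:main}

We can now compare the periods of $L_\phi$ with the symmetries of $X_\phi$. We will use twice the following fact: if $\Gamma$ is covered by finitely many right cosets of a subgroup $J\subset\widehat\Gamma$, then $\Gamma\cap J$ has finite index in $\Gamma$.

\subsection{Periods obstruct homogeneity}

The main step is to evaluate a closed word inside a group of isometries.

\begin{proposition}\label{prop:main}
Let $\phi$ be a nonzero homogeneous quasimorphism. Suppose that $X_\phi$ is coarsely equivalent to a metric space $Y$ on which a group $H$ acts coboundedly by isometries. Then all closed words in some finite index subgroup of $\Gamma$ have period zero.
\end{proposition}

\begin{proof}
Let $q:X_\phi\to Y$ be a coarse equivalence with coarse inverse $\bar q$, and put $f_h=\bar q\circ h\circ q$. These maps are coarse equivalences of a geodesic space, with bounds independent of $h$. So they are $(K,C)$-quasi-isometries for fixed $K$ and $C$. Moreover $f_{hh'}$ is at uniformly bounded distance from $f_hf_{h'}$, and the points $f_h(e,0)$ are coarsely dense in $X_\phi$.

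By Theorem~\ref{thm:linear}, the elements $h$ with $f_h$ even form a subgroup $H_0$ of index at most two, and
\[ H_0\to\widehat\Gamma\times\R,\qquad h\mapsto(B_h,\tau_h):=(B_{f_h},\tau_{f_h}) \]
is a homomorphism. The points $f_h(e,0)$ with $h\in H_0$ are still coarsely dense. Indeed, if $h_1\notin H_0$ is fixed, then $f_{hh_1}(e,0)$ is at uniformly bounded distance from $f_h(e,0)$.

Write $\sigma_h=\sigma_{f_h}(e)$. Theorem~\ref{thm:linear}(iii), with $g=e$, gives one constant $R$ such that
\begin{equation}\label{eq:uniform}
\sigma_h\in B_hF\quad\text{and}\quad|\tau_h-\phi(\sigma_h)|\le R\qquad(h\in H_0),
\end{equation}
where $F=\{B\in\widehat\Gamma:\|B\|\le R\}$. This set is finite by Lemma~\ref{lem:discrete}.

Let $J=\{B_h:h\in H_0\}$. The $\sigma_h$ are coarsely dense in $T$, so $\Gamma\subset JFF'$ for a finite set $F'\subset\Gamma$. Hence $\Gamma_0:=\Gamma\cap J$ has finite index in $\Gamma$.

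Suppose that $h\in H_0$ and $B_h=g\in\Gamma_0$. By \eqref{eq:uniform} we have $\sigma_h\in g(F\cap\Gamma)$, and so
\[ |\tau_h-\phi(g)|\le R+D+\max_{F\cap\Gamma}|\phi|. \]
The right-hand side does not depend on $h$. Applying this to $h^k$, dividing by $k$ and letting $k\to\infty$, we obtain
\begin{equation}\label{eq:exact}
\tau_h=\phi(B_h)\qquad\text{whenever $h\in H_0$ and $B_h\in\Gamma_0$.}
\end{equation}

Now let $w=(g_1,\dots,g_n)$ be a closed word in $\Gamma_0$. Choose $h_i\in H_0$ with $B_{h_i}=g_i$, and put $h=h_1\cdots h_n$. We compute $\tau_h$ in two ways. Letter by letter, \eqref{eq:exact} gives $\tau_h=\sum_i\phi(g_i)=\per(w)$. On the other hand $B_h=e$, so \eqref{eq:exact} gives $\tau_h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Conditions (c) and (d) are equivalent by Proposition~\ref{prop:assoc}. If (d) holds, then $D=0$ and the maps $\lambda_u$ are isometries. The coarsely dense subspace $L_\phi\subset X_\phi$ is then homogeneous, which gives (a). Clearly (a) implies (b). If (b) holds, then either $\phi=0$ or Propositions~\ref{prop:main} and~\ref{prop:assoc} apply. In both cases (d) holds.
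\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Apply Proposition~\ref{prop:additive} and Theorem~\ref{thm:B} to the quasimorphism $\phi_*$ of Example~\ref{ex:brooks}.
\end{proof}

\subsection{Quasi-isometry classes}

The linear part also shows that $X_\phi$ almost determines $\phi$.

\begin{proposition}\label{prop:classes}
A quasi-isometry class contains $X_\phi$ for at most countably many nonzero homogeneous $\phi$.
\end{proposition}

\begin{proof}
A composition of two odd quasi-isometries is even. So it suffices to show that, for fixed $\psi$, only countably many $\phi$ admit an even quasi-isometry $f:X_\phi\to X_\psi$.

Put $B=B_f$. By Theorem~\ref{thm:linear}(iii) and Lemma~\ref{lem:discrete}, there is a finite set $F\subset\widehat\Gamma$ with $Bg\in\sigma_f(g)F$ for all $g\in\Gamma$. Then $\Gamma\subset(B^{-1}\Gamma B)B^{-1}F$, so $\Gamma_1=\Gamma\cap B^{-1}\Gamma B$ has finite index in $\Gamma$. For $g\in\Gamma_1$, the element $\sigma_f(g)^{-1}BgB^{-1}$ lies in the finite set $FB^{-1}\cap\Gamma$. The second estimate in Theorem~\ref{thm:linear}(iii) shows that $\phi(g)-\psi(BgB^{-1})$ is bounded on $\Gamma_1$. Being homogeneous, it vanishes there. Every element of $\Gamma$ has a positive power in $\Gamma_1$, so $\phi$ is determined by $\psi$ and $B$. The group $\widehat\Gamma$ is countable, and the result follows.
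\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $t>0$, the integer part $\lfloor t\phi_*\rfloor$ is a quasimorphism at bounded distance from $t\phi_*$. By Proposition~\ref{prop:graph}, the $12$-regular graph $\G_{\lfloor t\phi_*\rfloor}$ is connected, satisfies (i), and is quasi-isometric to $X_{t\phi_*}$. Since $t\phi_*$ is not a homomorphism, Theorem~\ref{thm:B} gives (ii). By Proposition~\ref{prop:classes}, these graphs represent continuum many quasi-isometry classes.
\end{proof}

\subsection{An approximate group}

Let $G=M_2(\Z)\rtimes(\Gamma\times\Z)$, where $(g,n)$ acts by $x\mapsto gxA^n$. This group is finitely presented. For $\phi=\phi_*$, consider the injection
\[ \iota:\Gamma\times M_2(\Z)\to G,\qquad (g,x)\mapsto(x,g,\phi(g)), \]
and let $\Lambda$ be its image.

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The set $\Lambda$ contains the unit, and it is symmetric because $\phi(g^{-1})=-\phi(g)$. For $u=(g,x)$ and $v=(h,y)$ we have
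\[ \iota(u)\,\iota(v)=\iota(uv)\cdot(0,e,c(g,h)). \]
The integer $c(g,h)$ is bounded, so $\Lambda$ is an approximate subgroup. Moreover,
\[ \iota(u)^{-1}\iota(v)=\bigl(\rho(g)^{-1}(y-x),\ g^{-1}h,\ \phi(h)-\phi(g)\bigr). \]
As $(u,v)$ ranges over a set of pairs, these elements form a finite set if and only if $d_T(g,h)+|y-x|_g$ is bounded. By Lemma~\ref{lem:box} and Proposition~\ref{prop:graph}, $\iota$ is a coarse equivalence from $\G_\phi$ to $\Lambda$. So $\Lambda$ is coarsely connected. A group with a left-invariant metric is a homogeneous metric space, so Theorem~\ref{thm:B} finishes the proof.
\end{proof}

\begin{remark}
Our graphs have exponential growth, and the construction needs a quasimorphism which is far from every homomorphism. It says nothing about roughly transitive graphs of polynomial growth. Also, the constant $K=1$ is obtained for the geodesic spaces $X_\phi$ only; we do not claim it for the graphs $\G_\phi$.
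\end{remark}

\end{document}
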